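\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\ula}{\underline{\lambda}}
\newcommand{\tT}{\tilde T}
\newcommand{\Lot}{\otimes^{L}}
\newcommand{\opp}{\mathrm{op}}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\rad}{rad}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
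\newtheorem{defn}[thm]{Definition}

\title[Finite Generation of Cohomology]{Finite Generation of Cohomology for Quiver Hecke and Tensor Product Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that cyclotomic quiver Hecke algebras and Webster's tensor product algebras have finitely generated cohomology, for every symmetrizable Cartan datum and over every field. The infinite projective resolutions that arise in the categorification of quantum group representations therefore have rational two-variable Poincar\'e series, with explicit denominators. We deduce that Webster's link homology has a rational Poincar\'e series for every simple Lie algebra and every labelling of the link.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $A$ be a finite-dimensional graded algebra over a field $\kk$. Two finite-dimensional graded $A$-modules $M$ and $N$ have a Poincar\'e series
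\begin{equation}\label{eqn:poincare}
\Phi_{M,N}(t,q)=\sum_{i,j} t^iq^j\dim\ext^i_A(M,N\langle j\rangle),
\end{equation}
where $\ext$ is taken in the category of graded modules and $\langle 1\rangle$ raises degrees by one. Suppose for the moment that $A$ is positively graded and that $A_0$ is a product of copies of $\kk$. Achar and Stroppel~\cite{AS} constructed a $q$-adic completion of the Grothendieck group in which the Euler characteristic of an infinite projective resolution converges. It gives a meaning to the formula
\begin{equation}\label{eqn:euler}
[M]=\sum_L \Phi_{M,L}(-1,q)\,[P(L)],
\end{equation}
where $L$ runs over the simple modules in degree $0$ and $P(L)$ is the projective cover. The coefficients in~\eqref{eqn:euler} are rational functions of $q$, because they are found by inverting the graded Cartan matrix. This says little about the resolution itself. By an example of Anick~\cite{An}, the series~\eqref{eqn:poincare} can fail to be rational.

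The completion was introduced in order to categorify fractions, namely those that relate canonical to dual canonical bases and those that occur in quantum invariants of tangles; see~\cite{AS,FSS}. In this setting one hopes that each denominator reflects a periodicity of the resolution, so that the infinite complexes are finitely generated over a ring of operators.

We prove that this is so for the algebras that categorify integrable highest weight modules and their tensor products. These are the cyclotomic quiver Hecke algebras of Khovanov--Lauda and Rouquier~\cite{KL1,KL2,Ro} and, more generally, Webster's algebras $T^{\ula}_\beta$~\cite{We}. Here $\ula=(\lambda_1,\dots,\lambda_\ell)$ is a sequence of dominant weights and $\beta$ is a sum of simple roots. The cyclotomic quiver Hecke algebras are the case $\ell=1$. Section~\ref{sect:notation} recalls the definitions.

\begin{thm}\label{thm:main}
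Let $A=T^{\ula}_\beta$, for any symmetrizable Cartan datum and over any field $\kk$. Put $n=\hgt\beta+\ell$.
\begin{enumerate}
\item There are Hochschild classes $c_k\in\HH^{2k}(A)$, for $1\le k\le n-1$, such that $\Ext^*_A(M,N)$ is a finitely generated $\kk[c_1,\dots,c_{n-1}]$-module for all finite-dimensional $A$-modules $M$ and $N$. So is $\HH^*(A)$.\label{it:fg}
\item If $M$ and $N$ are graded, then\label{it:rational}
\[
\Phi_{M,N}(t,q)\cdot\prod_{k=1}^{n-1}\ \prod_{d\in D_k}(1-t^{2k}q^d)
\]
is a Laurent polynomial, where $D_k$ is the finite set $D_k(\beta^+)$ of~\eqref{eqn:Dk}. If $A$ is graded Morita equivalent to a positively graded algebra with semisimple degree-zero part, then the factors with $d<2k$ can be omitted.
\item Let $\mathfrak g$ be a finite-dimensional simple Lie algebra, and let $\cL$ be a link labelled by arbitrary finite-dimensional irreducible representations of $\mathfrak g$. The graded dual of Webster's homology of $\cL$ is a finitely generated module over a bigraded polynomial ring in finitely many variables. In particular, its two-variable Poincar\'e series is a rational function.\label{it:links}
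\end{enumerate}
\end{thm}

Part~\eqref{it:fg} is the condition (Fg) on which the theory of support varieties rests~\cite{EHSST}. Its prototype is the theorem of Evens and Venkov on finite groups~\cite{Ev,Ve}. The closest earlier results concern special families. In affine type $A$, cyclotomic quiver Hecke algebras are blocks of cyclotomic Hecke algebras~\cite{BK,Ro}. Linckelmann~\cite{Li} proved finite generation for Hecke algebras of classical type in characteristic zero, with a restriction on the parameter in types $B$ and $D$; see also~\cite{BEM,NX}. Benson~\cite{Be} computed the cohomology of the nilCoxeter algebra. For $\mathfrak{sl}_2$ and $\ell=1$, the algebra $A$ is Morita equivalent to a complete intersection, and Gulliksen's theorem~\cite{Gu} applies. As for part~\eqref{it:links}, Webster's homology is finite-dimensional when all labels are minuscule~\cite{We}, and Hogancamp~\cite{Ho} proved finite generation of colored $\mathfrak{sl}_2$ homology over a polynomial ring. We know of no earlier result of this kind for a general Cartan datum.

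Our model is Venkov's proof, which uses Chern classes. A quiver Hecke algebra has no coproduct, its generators are not invertible, and its Mackey filtration need not split, so these classes must be built by hand. The Coxeter complex provides an Euler class of degree $2k$ for each parabolic subalgebra of rank $k$. The main step is to glue these Euler classes into a single class $c_k$. We obtain half of the degree $2k$ from a permutohedral complex, and the other half from local cohomology over the center. Gluing then reduces to an identity that can be tested at generic points, where it follows from a symmetry of the intertwiners.

The Euler classes are studied in Section~\ref{sect:euler} and glued in Section~\ref{sect:chern}. Section~\ref{sect:fg} proves parts~\eqref{it:fg} and~\eqref{it:rational} of the theorem. Part~\eqref{it:links} and some examples are treated in Section~\ref{sect:example}.

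\section{Notation and Definitions}
\label{sect:notation}

\subsection{Quiver Hecke algebras}
Fix a finite set $I$ and a symmetric bilinear form on $\bigoplus_{i\in I}\Z\alpha_i$ such that $(\alpha_i,\alpha_i)\in2\Z_{>0}$, and such that $a_{ij}=2(\alpha_i,\alpha_j)/(\alpha_i,\alpha_i)$ lies in $\Z_{\le0}$ for $i\ne j$. Put $Q_{ii}=0$. For $i\ne j$, fix polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ in $\kk[u,v]$. We require that $Q_{ij}$ be homogeneous of degree $-2(\alpha_i,\alpha_j)$, where $\deg u=(\alpha_i,\alpha_i)$ and $\deg v=(\alpha_j,\alpha_j)$, and that the coefficient of $u^{-a_{ij}}$ be nonzero.

Let $P=\bigoplus_{\bi\in I^n}\kk[x_1,\dots,x_n]e(\bi)$, where the $e(\bi)$ are orthogonal idempotents. The symmetric group $W=S_n$ acts on $P$. Its simple reflections $s_a$ are indexed by $S=\{1,\dots,n-1\}$, its length function is $l$, and its longest element is $w_0$. The \emph{quiver Hecke algebra} $R=R_n$ is generated by $P$ and elements $\tau_a$, $a\in S$, subject to $\tau_a\tau_b=\tau_b\tau_a$ for $|a-b|>1$ and
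\begin{gather*}
\tau_ag-s_a(g)\tau_a=\sum_{i_a=i_{a+1}}\frac{s_a(g)-g}{x_a-x_{a+1}}e(\bi)\qquad(g\in P),\\
\tau_a^2e(\bi)=Q_{i_ai_{a+1}}(x_a,x_{a+1})e(\bi),\\
(\tau_{a+1}\tau_a\tau_{a+1}-\tau_a\tau_{a+1}\tau_a)e(\bi)
=\delta_{i_a,i_{a+2}}\frac{Q_{i_ai_{a+1}}(x_a,x_{a+1})-Q_{i_ai_{a+1}}(x_{a+2},x_{a+1})}{x_a-x_{a+2}}e(\bi).
\end{gather*}
It is graded by $\deg x_ae(\bi)=(\alpha_{i_a},\alpha_{i_a})$ and $\deg\tau_ae(\bi)=-(\alpha_{i_a},\alpha_{i_{a+1}})$. It is the product of algebras $R_\beta$ with $\hgt\beta=n$, where $R_\beta$ is cut out by the $e(\bi)$ with $\sum_a\alpha_{i_a}=\beta$.

Choose a reduced expression for each $w\in W$, and let $\tau_w$ be the corresponding product. The \emph{basis theorem}~\cite{KL1,KL2,Ro} says that the $\tau_w$ form a basis of $R$ over $P$ on either side. Put $F_j=\bigoplus_{l(w)\le j}\tau_wP$. The relations give $g\tau_w\equiv\tau_ww^{-1}(g)$ modulo $F_{l(w)-1}$, and
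\begin{equation}\label{eqn:nilcox}
\tau_{a_1}\cdots\tau_{a_j}\equiv
\begin{cases}\tau_w&\text{if $s_{a_1}\cdots s_{a_j}$ is a reduced expression for $w$,}\\0&\text{if this expression is not reduced}\end{cases}
\pmod{F_{j-2}}.
\end{equation}

The subring $Z=Z_n=P^W$ is central. It is a product of graded polynomial rings $Z_\beta$ in $n$ variables, and $R_\beta$ is free of finite rank over $Z_\beta$.

A subset $J\subset S$ corresponds to a composition $(n_1,\dots,n_{n-|J|})$ of $n$, whose parts divide $\{1,\dots,n\}$ into \emph{blocks}. Let $W_J$ be the parabolic subgroup, and let $R_J=\bigotimes_jR_{n_j}$ be the subalgebra generated by $P$ and the $\tau_a$ with $a\in J$. Its central subring $Z_J=P^{W_J}$ is $\bigotimes_jZ_{n_j}$. The algebra $R$ is free over $R_J$ on either side. On the right, a basis is given by the $\tau_w$ for which $w$ has no right descent in $J$.

\subsection{Intertwiners}
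Put
\[
\varphi_ae(\bi)=\begin{cases}(\tau_ax_a-x_a\tau_a)e(\bi)&\text{if $i_a=i_{a+1}$,}\\ \tau_ae(\bi)&\text{otherwise,}\end{cases}
\qquad
\mu_{ab}=\sum_{\bi}\bigl(Q_{i_ai_b}(x_a,x_b)+\delta_{i_a,i_b}\bigr)e(\bi).
\]
When $i_a=i_{a+1}$, we have
\begin{equation}\label{eqn:phi}
\varphi_ae(\bi)=\bigl((x_{a+1}-x_a)\tau_a-1\bigr)e(\bi)=\bigl(\tau_a(x_a-x_{a+1})+1\bigr)e(\bi).
\end{equation}

\begin{lem}[{\cite[\S1.3]{KKK}}]\label{lem:inter}
The $\varphi_a$ satisfy the braid relations, and so define elements $\varphi_w$ for $w\in W$. These have the following properties.
\begin{enumerate}
\item $\varphi_wg=w(g)\varphi_w$ for $g\in P$.
\item $\varphi_w\tau_a=\tau_{w(a)}\varphi_w$ if $w(a+1)=w(a)+1$.
\item $\varphi_{w^{-1}}\varphi_w=\mu_w$, where $\mu_w$ is the product of the $\mu_{ab}$ with $a<b$ and $w(a)>w(b)$.
\end{enumerate}
\end{lem}

\subsection{Tensor product algebras}
\label{subsect:tensor}
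We realize Webster's algebras by treating the red strands as additional vertices, in the spirit of~\cite{We2}. Let $\lambda_1,\dots,\lambda_\ell$ be dominant integral weights, with $\ell\ge1$. Enlarge $I$ by \emph{red} letters $\infty_1,\dots,\infty_\ell$, and call the letters of $I$ \emph{black}. For $i\in I$ and $a<b$, put
\begin{gather*}
(\alpha_{\infty_a},\alpha_{\infty_a})=2,\qquad
(\alpha_{\infty_a},\alpha_{\infty_b})=-1,\qquad
(\alpha_{\infty_a},\alpha_i)=-(\lambda_a,\alpha_i),\\
Q_{\infty_a\infty_b}(u,v)=u-v,\qquad
Q_{i\infty_a}(u,v)=\bigl(u+v^{(\alpha_i,\alpha_i)/2}\bigr)^{\langle\alpha_i^\vee,\lambda_a\rangle}.
\end{gather*}
This is again a datum of the kind considered above. Put $\beta^+=\beta+\sum_a\alpha_{\infty_a}$. Let $y_a\in Z_{\beta^+}$ be the dot on the strand $\infty_a$, that is, the sum of the $x_be(\bi)$ with $i_b=\infty_a$. Put $\bar R=R_{\beta^+}/(y_1,\dots,y_\ell)$.

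Let $e$ be the sum of the $e(\bi)$ in which the red letters appear in the order $\infty_1,\dots,\infty_\ell$. Let $e_v$ be the sum of those that moreover begin with a black letter; such words are called \emph{violating}. Define
\[
\tT=e\bar Re,\qquad T=T^{\ula}_\beta=\tT/\tT e_v\tT.
\]
The algebra $\tT$ has a basis of diagrams with no red--red crossings and no red dots, and these diagrams obey Webster's relations, up to sign conventions. Comparing bases shows that $\tT$ and $T$ are the algebras of~\cite[\S4]{We}. It is shown there that $T$ is finite-dimensional, and that for $\ell=1$ it is the cyclotomic quotient of $R_\beta$ attached to $\lambda_1$.

\subsection{Hochschild classes}
In Sections~\ref{sect:euler} and~\ref{sect:chern}, the left and right actions of $Z$ on a bimodule are required to agree, and morphisms are taken in the derived category of such bimodules. We write $\HH^*(R/Z)=\Ext^*_{R\otimes_ZR^{\opp}}(R,R)$. Gradings are ignored unless they are mentioned.

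A Hochschild class $c\colon A\to A[2k]$ of an algebra $A$ acts on the derived category of $A$-modules by the natural transformation $c\Lot_A(-)$, and hence on all $\Ext$ groups. It has \emph{bidegree} $(2k,d)$ if it comes from a degree-preserving morphism $A\to A\langle d\rangle[2k]$.

For $\nu=\alpha_{i_1}+\dots+\alpha_{i_m}$, put $d(\nu)=\sum_a(\alpha_{i_a},\alpha_{i_a})-(\nu,\nu)$. This is twice the degree of $\tau_{w_0}$ in $R_\nu$. For $\beta$ of height $n$, put
\begin{equation}\label{eqn:Dk}
D_k(\beta)=\{d(\nu_1)+\dots+d(\nu_{n-k})\mid\beta=\nu_1+\dots+\nu_{n-k}\},
\end{equation}
where the $\nu_j$ are nonempty sums of simple roots.

Finally, let $\ff=(f_1,\dots,f_k)$ be a regular sequence in a commutative ring $Z'$. Projecting the Koszul complex onto its last term gives a morphism
\[
\kappa(\ff)\colon Z'/(\ff)\to Z'[k].
\]
A permutation of the $f_j$ multiplies $\kappa(\ff)$ by its sign.

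\section{The Euler Class of the Coxeter Complex}
\label{sect:euler}

In this section we construct the Euler classes and show that they factor through suitable complete intersections in $\Spec Z$.

\subsection{Two complexes of bimodules}
Put $B=R\otimes_PR$. For $J\subset S$, define a quotient and a subbimodule of $B$ by
\[
\Delta_J=R\otimes_{R_J}R,\qquad \Pi_J=\bigcap_{a\in J}\ker(B\to\Delta_{\{a\}}).
\]
Write $\Omega=\Omega_n=\Pi_S$. If $J$ corresponds to $(n_1,n_2,\dots)$, let $\Omega_J$ be the $R_J$-bimodule $\bigotimes_j\Omega_{n_j}$.

The \emph{Coxeter complex} $X$ has terms $X_j=\bigoplus_{|S\setminus J|=j}\Delta_J$. Its differential is the sum of the quotient maps that merge two adjacent blocks, the merge of the $i$th block with the next having sign $(-1)^i$.

The \emph{permutohedral complex} $Y$ has terms $Y_j=\bigoplus_{|J|=j}\Pi_J$. The component $\Pi_L\to\Pi_{L\setminus\{a\}}$ of its differential is the inclusion, with sign $(-1)^{\#\{b\in L\mid b<a\}}$.

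The following argument is the usual one for Hecke algebras; compare~\cite{Ka,LS}.

\begin{lem}\label{lem:coxeter}
\begin{enumerate}
\item The only homology of $X$ is $H_{n-1}(X)=\Omega$. As a right module, $\Omega$ is free on one element $\xi=\xi_n$, and $r\xi=\xi\sigma(r)$ for a $Z$-linear involution $\sigma$ of $R$. Thus $\Omega\otimes_R\Omega\cong R$. On $R_\nu$, this is a graded isomorphism with $R_\nu\langle d(\nu)\rangle$.
\item We have $\Pi_J=R\otimes_{R_J}\Omega_J\otimes_{R_J}R$, and the multiplication map $Y_0=B\to R$ is a quasi-isomorphism $Y\to R$.
\end{enumerate}
\end{lem}
\begin{proof}
Filter $B=\bigoplus_w\tau_w\otimes R$ by the length of $w$, and give $\Delta_J$ and $\Pi_J$ the induced filtrations. Then $\gr\Delta_J$ is the sum of the $\tau_w\otimes R$ for which $w$ has no right descent in $J$. So the part of $\gr X$ indexed by $w$ is $R$ tensored with the cube complex on the set of non-descents of $w$. This is acyclic unless $w=w_0$. Hence the homology of $X$ is $\Omega$, and $\Omega$ is freely generated on the right by a unique element
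\[
\xi=\tau_{w_0}\otimes1+\sum_{b\in S}\tau_{w_0s_b}\otimes r_b+(\text{shorter terms}).
\]
By uniqueness, the component of $\xi$ in $R_\nu\otimes_PR_\nu$ is homogeneous of degree $d(\nu)/2$.

The equation $r\xi=\xi\sigma(r)$ defines an algebra endomorphism $\sigma$, and $\sigma(r)$ is the coefficient of $\tau_{w_0}$ in $r\xi$. Thus $\sigma(g)=w_0(g)$ for $g\in P$. The image of $\xi$ in $\Delta_{\{b\}}$ is zero, and by~\eqref{eqn:nilcox} its coefficient of $\tau_{w_0s_b}$ is $\tau_b+r_b$. So $r_b=-\tau_b$. By~\eqref{eqn:nilcox} again, the only term of $\xi$ that contributes to the coefficient of $\tau_{w_0}$ in $\tau_a\xi$ is the one with $s_aw_0s_b=w_0$. Hence $\sigma(\tau_a)=-\tau_{n-a}$, and $\sigma$ is an involution.

The formula for $\Pi_J$ holds because $R$ is free over $R_J$ on both sides. It shows that $\gr\Pi_J$ is the sum of the $\tau_w\otimes R$ for which every element of $J$ is a right descent of $w$. The part of $\gr Y$ indexed by $w$ is therefore acyclic unless $w=1$. The multiplication map kills $\Pi_{\{a\}}$ and is bijective on $1\otimes R$, which finishes the proof.
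\end{proof}

We write $\xi_J=\bigotimes_j\xi_{n_j}$ for the generator of $\Omega_J$, and hence of $\Pi_J$.

\subsection{Local splitting}
A $\bar\kk$-point of $\Spec Z$ is a multiset of $n$ pairs $(i,u)\in I\times\bar\kk$. Join two of its members $(i,u)$ and $(j,v)$ if they are equal, or if $i\ne j$ and $Q_{ij}(u,v)=0$. We call the connected components \emph{clusters}. It is well known that intertwiners allow one to separate different clusters. We need the following form of this principle.

\begin{lem}\label{lem:local}
Let $\hat Z$ be the completion of $Z\otimes\bar\kk$ at a point with $p$ clusters. Then $X\otimes_Z\hat Z$ is homotopy equivalent, as a complex of bimodules, to a complex that vanishes in degrees less than $p-1$.
\end{lem}
\begin{proof}
A hat will denote base change to $\hat Z$. Number the clusters, and let their sizes be $m_1,\dots,m_p$. The ring $\hat P$ is a product of local rings, one for each ordering of our multiset. Let $\bh=(h_1,\dots,h_n)$ be a word in which each letter $h\in\{1,\dots,p\}$ occurs $m_h$ times. Let $e_\bh\in\hat P$ be the sum of the idempotents of those orderings whose $a$th entry lies in cluster $h_a$ for all $a$.

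If $h_a=h_{a+1}$, then $e_\bh$ is fixed by $s_a$ and commutes with $\tau_a$. If $h_a\ne h_{a+1}$, then $\mu_{a,a+1}$ is invertible on $e_\bh$, and $x_a-x_{a+1}$ is invertible on $e_\bh e(\bi)$ whenever $i_a=i_{a+1}$. In this case $\tau_ae_\bh\in\varphi_ae_\bh\hat P+\hat P$, by~\eqref{eqn:phi}. So $\hat R_J$ is generated by $\hat P$ and the elements
\begin{equation}\label{eqn:gens}
\tau_ae_\bh\quad(a\in J,\ h_a=h_{a+1}),\qquad
\varphi_ae_\bh\quad(a\in J,\ h_a\ne h_{a+1}).
\end{equation}

We have $\hat B=\bigoplus_\bh B_\bh$, where $B_\bh=\hat Re_\bh\otimes_{\hat P}e_\bh\hat R$. Let $\bh_0$ be the weakly increasing word, and let $w$ be the shortest permutation taking $\bh$ to $\bh_0$. By Lemma~\ref{lem:inter}, the element $\chi=\varphi_we_\bh$ has an inverse $\chi^{-1}\in e_\bh\hat Re_{\bh_0}$, and we get an isomorphism
\[
\iota_\bh\colon B_\bh\to B_{\bh_0},\qquad r\otimes r'\mapsto r\chi^{-1}\otimes\chi r'.
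\]
It does not change if $\chi$ is multiplied by a unit of $\hat P$.

The bimodule $\hat\Delta_J$ is the quotient of $\hat B$ by the relations that move the elements~\eqref{eqn:gens} across the tensor sign. By Lemma~\ref{lem:inter}, the relation for $\varphi_ae_\bh$ identifies $B_\bh$ with $B_{s_a\bh}$ by means of $\iota_{s_a\bh}^{-1}\iota_\bh$, and $\iota_\bh$ carries the relation for $\tau_ae_\bh$ to the relation for $\tau_{w(a)}e_{\bh_0}$. Hence $\hat\Delta_J$ has one summand for each $W_J$-orbit of words. If $J$ corresponds to the composition $\bn$, we obtain
\begin{equation}\label{eqn:diag}
\hat\Delta_J\cong\bigoplus_{\bn=\bn^1+\dots+\bn^p}G(\bn^1,\dots,\bn^p).
\end{equation}
Here $\bn^h$ is a composition of $m_h$, with zero parts allowed, which records how often $h$ occurs in each block. The bimodule $G(\bn^1,\dots,\bn^p)$ is the quotient of $B_{\bh_0}$ by the relations for those $\tau_ae_{\bh_0}$ such that $a$ and $a+1$ lie in one block of the concatenation of $\bn^1,\dots,\bn^p$. The isomorphisms~\eqref{eqn:diag} commute with the quotient maps that merge adjacent blocks.

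The definition of $G$ makes sense when the $\bn^h$ have different lengths. Let $G_{j_1,\dots,j_p}$ be the sum of the $G(\bn^1,\dots,\bn^p)$ in which $\bn^h$ has $j_h$ parts, zero parts being allowed. This is a $p$-fold simplicial bimodule, with the operators of the bar construction in each direction. Namely, the degeneracies insert a zero part, and the inner faces merge adjacent parts. An outer face deletes the first or last part if that part is zero, and vanishes otherwise.

By~\eqref{eqn:diag}, the normalized complex of the diagonal of $G$ is $\hat X[1]$. By the Eilenberg--Zilber--Cartier theorem~\cite[\S2]{DP}, it is homotopy equivalent to the total complex of $G$. Since every $m_h$ is positive, $G_{j_1,\dots,j_p}$ vanishes unless every $j_h$ is positive. So the total complex vanishes in degrees less than $p$.
\end{proof}

\subsection{Euler classes}
By Lemma~\ref{lem:coxeter}, the Coxeter complex defines a morphism $R\to\Omega[n-1]$. Tensoring it with $\Omega$, we obtain
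\[
\gamma_n\colon\Omega\to R[n-1].
\]
For $n=1$ this is the identity of $R$.

\begin{prop}\label{prop:koszul}
There are a sequence $\ff^n=(f_1,\dots,f_{n-1})$ in $Z$ and a bimodule map $\psi_n\colon\Omega\to R/(\ff^n)$ with the following properties.
\begin{enumerate}
\item In each $Z_\beta$, the sequence $(x_1\cdots x_n,f_1,\dots,f_{n-1})$ is a homogeneous system of parameters.\label{it:sop}
\item $\gamma_n=(R\otimes_Z\kappa(\ff^n))\circ\psi_n$.
\end{enumerate}
\end{prop}
\begin{proof}
We may work in one factor $Z_\beta$ at a time. Let $U_j=\ker(X_j\to X_{j-1})$, so that $U_0=R$ and $U_{n-1}=\Omega$. For $0\le j\le n-2$, let $\epsilon_j\in\Ext^1(U_j,U_{j+1})$ be the class of
\[
0\to U_{j+1}\to X_{j+1}\to U_j\to0,
\]
and let $\mathfrak a_j\subset Z_\beta$ be its annihilator. This is a homogeneous ideal.

At a point with at least $j+2$ clusters, Lemma~\ref{lem:local} writes the identity of $\hat X_j$ as $\partial h+h\partial$ for a homotopy $h$. The restriction of $h$ to $\hat U_j$ then splits the completed sequence. Since $\Ext^1$ commutes with this flat base change, every point of the zero set $V(\mathfrak a_j)$ has at most $j+1$ clusters.

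Up to a scalar, each $Q_{ii'}$ with $i\ne i'$ is monic in each variable. So one coordinate in a cluster determines the others up to finitely many choices. By homogeneity, if one of them is zero, then all are. Putting $\delta=x_1\cdots x_n$, we conclude that
\[
\dim V(\mathfrak a_j,\delta)\le j.
\]
By homogeneous prime avoidance, we can now choose homogeneous elements $f_j\in\mathfrak a_{n-1-j}$ of positive degree, for $j=1,\dots,n-1$ in turn, such that $V(\delta,f_1,\dots,f_j)$ has dimension $n-1-j$. This gives~\eqref{it:sop}. In particular, $\ff^n$ is a regular sequence.

Put $\Omega^{(j)}=\Omega/(f_1,\dots,f_j)\Omega$. As $\Omega$ is flat over $Z$, there are exact sequences
\[
0\to\Omega^{(j-1)}\xrightarrow{f_j}\Omega^{(j-1)}\to\Omega^{(j)}\to0,
\]
with classes $\partial_j$. We construct bimodule maps $g_j\colon U_{n-1-j}\to\Omega^{(j)}$, starting from $g_0=\mathrm{id}$. Given $g_{j-1}$, the class $g_{j-1}\epsilon_{n-1-j}$ is killed by $f_j$. By the long exact sequence, it equals $\partial_jg_j$ for some $g_j$. In the end we have
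\[
\epsilon_{n-2}\cdots\epsilon_0=\partial_1\cdots\partial_{n-1}g_{n-1}=\pm(\Omega\otimes_Z\kappa(\ff^n))\circ g_{n-1}.
\]
The left side is the class of the Coxeter complex, up to sign. Tensoring with $\Omega$ gives the result.
\end{proof}

Fix such data once and for all, for every $n$. Let $J$ correspond to $(n_1,n_2,\dots)$, and put $k=|J|$. The concatenation $\ff^J$ of the $\ff^{n_j}$ is a regular sequence of length $k$ in $Z_J$. Put $\psi_J=\bigotimes_j\psi_{n_j}$ and
\begin{equation}\label{eqn:gammaJ}
\gamma_J=(R_J\otimes_{Z_J}\kappa(\ff^J))\circ\psi_J\colon\Omega_J\to R_J[k].
\end{equation}
Up to sign, this is the external product of the $\gamma_{n_j}$.

Let $Y^J\subset Y$ be the permutohedral complex of $R_J$. Its terms are the $R_J\otimes_{R_K}\Omega_K\otimes_{R_K}R_J$ with $K\subset J$, and it resolves $R_J$ by the argument of Lemma~\ref{lem:coxeter}. Projection onto its last term gives a morphism $u_J\colon R_J\to\Omega_J[k]$.

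\begin{defn}
The \emph{Euler class} of $R_J$ is $v_J=\gamma_J\circ u_J\colon R_J\to R_J[2k]$.
\end{defn}

\begin{lem}\label{lem:cone}
The cone of $v_J$ lies in the triangulated category generated by the bimodules $R_J\otimes_{R_K}V$, where $K\subsetneq J$ and $V$ is an $(R_K,R_J)$-bimodule that is free of rank one over $R_J$. On the factor $\bigotimes_jR_{\nu_j}$ of $R_J$, the class $v_J$ has bidegree $(2k,\sum_jd(\nu_j))$.
\end{lem}
\begin{proof}
Up to shift, the cone of $u_J$ is $Y^J$ with its last term removed. Similarly, the cone of $\gamma_n$ is a complex whose terms are sums of the $R\otimes_{R_K}\Omega$ with $K\ne S$. The first assertion follows from the octahedral axiom. The second follows from Lemma~\ref{lem:coxeter}, since the differentials of $X$ and $Y$ preserve degrees.
\end{proof}

\section{Chern Classes}
\label{sect:chern}

Throughout this section we fix $k$ with $1\le k\le n-1$. Our aim is the following gluing statement.

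\begin{thm}\label{thm:chern}
There is a class $c_k\in\HH^{2k}(R/Z)$ such that, for every $J$ with $|J|=k$, the two morphisms of $R_J$-bimodules
\begin{equation}\label{eqn:restrict}
R_J\to R\xrightarrow{c_k}R[2k]
\qquad\text{and}\qquad
R_J\xrightarrow{v_J}R_J[2k]\to R[2k]
\end{equation}
are equal. Its component on $R_\beta$ can be chosen to be a sum of classes of bidegrees $(2k,d)$ with $d\in D_k(\beta)$.
\end{thm}

\subsection{Local cohomology}
Let $E^\bullet$ be the minimal injective resolution of the regular ring $Z$. Thus $E^j$ is the sum of the injective hulls of $Z/\mathfrak p$, for the primes $\mathfrak p$ of height $j$. Put $\cH=\ker(E^k\to E^{k+1})$. The inclusion of $\cH$ gives a morphism $\iota\colon\cH\to Z[k]$. All associated primes of $\cH$ have height $k$, and $R$ is projective over $Z$. Hence
\begin{equation}\label{eqn:pure}
\text{an element of $R\otimes_Z\cH$ killed by an ideal of $Z$ of height ${}>k$ is zero.}
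\end{equation}

Let $|J|=k$. The ring $Z_J$ is regular, and is finite and projective over $Z$. So $\Hom_Z(Z_J,Z)$ is projective over $Z_J$, and $Z_J\otimes_ZE^\bullet$ is an injective resolution of $Z_J$. If $\ff$ is a regular sequence of length $k$ in $Z_J$, then $Z_J/(\ff)$ has no nonzero map to $Z_J\otimes_ZE^j$ for $j<k$. Therefore $\kappa(\ff)$ factors \emph{uniquely} as a module map
\[
[\ff]\colon Z_J/(\ff)\to Z_J\otimes_Z\cH
\]
followed by $Z_J\otimes_Z\iota$. By uniqueness, $[\ff]$ changes by the sign under a permutation of $\ff$, and is natural for isomorphisms of $Z$-algebras.

Consider the map of $R_J$-bimodules
\[
\Omega_J\xrightarrow{\psi_J}R_J/(\ff^J)\xrightarrow{[\ff^J]}R_J\otimes_Z\cH,
\]
and let $\eta_J$ be the image of $\xi_J$. By Lemma~\ref{lem:coxeter}, it induces a map of $R$-bimodules
\[
\omega_J\colon\Pi_J\to R\otimes_Z\cH,\qquad r\xi_Jr'\mapsto r\eta_Jr'.
\]
Together these define a map $\omega\colon Y_k\to R\otimes_Z\cH$. We will show that $\omega$ is a cocycle.

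\subsection{The middle action}
For $g\in P$ and $w\in W$, define bimodule endomorphisms of $B$ by
\[
g*(r\otimes r')=rg\otimes r',\qquad
\theta_w(r\otimes r')=r\varphi_{w^{-1}}\otimes\varphi_wr'.
\]
By Lemma~\ref{lem:inter}, the map $\theta_w$ is well defined, and $\theta_w(g*\zeta)=w(g)*\theta_w(\zeta)$. Also $\theta_w$ is the product of the $\theta_{s_a}$ along any reduced expression for $w$. If $g\in Z_J$, then $g$ is central in $R_J$, so $g*(r\xi_Jr')=rg\xi_Jr'$. In particular, $g*\Pi_J\subset\Pi_J$, and
\begin{equation}\label{eqn:kill}
\omega_J(g*\zeta)=0\qquad\text{for $g\in(\ff^J)$ and $\zeta\in\Pi_J$.}
\end{equation}

\begin{lem}\label{lem:sign}
If $L\subset S$, $w\in W_L$ and $\zeta\in\Pi_L$, then $\theta_w(\zeta)=(-1)^{l(w)}w(\mu_w)*\zeta$.
\end{lem}
\begin{proof}
By induction on $l(w)$, it is enough to show that $\theta_{s_a}(\zeta)=-\mu_{a,a+1}*\zeta$ for $\zeta\in\Pi_{\{a\}}$. This bimodule is generated by $\zeta=\tau\otimes1-1\otimes\tau$, where we drop the index $a$. On the idempotents with $i_a\ne i_{a+1}$, we have $\varphi=\tau$ and $\tau^2=\mu_{a,a+1}$, so
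\[
\theta(\zeta)=\tau^2\otimes\tau-\tau\otimes\tau^2=-\mu_{a,a+1}*\zeta.
\]
On the other idempotents, $\mu_{a,a+1}=1$, and~\eqref{eqn:phi} gives $\tau\varphi=\tau$ and $\varphi\tau=-\tau$. Using~\eqref{eqn:phi} once more, we find
\[
\theta(\zeta)=\tau\otimes\bigl((x_{a+1}-x_a)\tau-1\bigr)+\bigl(\tau(x_a-x_{a+1})+1\bigr)\otimes\tau=-\zeta.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:cocycle}
The map $\omega$ vanishes on the image of $Y_{k+1}\to Y_k$.
\end{prop}
\begin{proof}
Let $|L|=k+1$ and $\zeta\in\Pi_L$. Removing an element from $L$ amounts to cutting one block of $L$ in two. Fix a block, of size $m$, and write $m=a+b$ with $a,b>0$. Let $J$ and $J'$ be obtained by cutting it into pieces of sizes $(a,b)$ and $(b,a)$, respectively. Up to a common sign that depends only on the block, the corresponding components of the differential have signs $(-1)^a$ and $(-1)^b$. It therefore suffices to prove that
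\begin{align}
(-1)^a\omega_J(\zeta)+(-1)^b\omega_{J'}(\zeta)&=0&&\text{if $a\ne b$,}\label{eqn:pair}\\
\omega_J(\zeta)&=0&&\text{if $a=b$.}\label{eqn:self}
\end{align}

Let $w\in W_L$ exchange the two pieces of $J$, keeping the order within each. It has length $ab$, and $\mu=\mu_w$ lies in $Z_J$. Let $\sw\colon R_J\to R_{J'}$ be the $Z$-algebra isomorphism that exchanges the two tensor factors. By Lemma~\ref{lem:inter},
\[
\varphi_wr=\sw(r)\varphi_w,\qquad r\varphi_{w^{-1}}=\varphi_{w^{-1}}\sw(r)\qquad(r\in R_J).
\]
The isomorphism $\sw$ takes $\xi_J$ to $\xi_{J'}$ and $\psi_J$ to $\psi_{J'}$. It takes $\ff^J$ to a permutation of $\ff^{J'}$ of sign $\varepsilon=(-1)^{(a-1)(b-1)}$. Consequently,
\[
\theta_w(\xi_J)=\varphi_{w^{-1}}\xi_{J'}\varphi_w,\qquad
\eta_{J'}\varphi_w=\varepsilon\varphi_w\eta_J.
\]
Thus $\omega_{J'}(\theta_w(\xi_J))=\varepsilon\mu\eta_J$. As $\xi_J$ generates $\Pi_J$, we get
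\[
\omega_{J'}(\theta_w(\zeta'))=\varepsilon\,\omega_J(\mu*\zeta')\qquad\text{for all $\zeta'\in\Pi_J$.}
\]
Take $\zeta'=z*\zeta$ with $z\in Z_J$. By Lemma~\ref{lem:sign}, we have $\theta_w(\zeta')=(-1)^{ab}w(z\mu)*\zeta$. Since $(-1)^{ab}\varepsilon=-(-1)^{a+b}$, this shows that
\begin{equation}\label{eqn:key}
(-1)^a\omega_J(g*\zeta)+(-1)^b\omega_{J'}(w(g)*\zeta)=0
\end{equation}
for all $g\in\mu Z_J$. By~\eqref{eqn:kill}, the same equation holds for all $g$ in the ideal $\mathfrak b=(\mu,\ff^J)$.

Over $\bar\kk$, each irreducible component of $V(\ff^J)\subset\Spec Z_J$ is a product of $n-k$ one-dimensional cones, one for each block of $J$. By Proposition~\ref{prop:koszul}\eqref{it:sop}, it contains a point whose coordinates are all nonzero in the first of our two pieces, and are zero in every other block. At such a point $\mu$ does not vanish, because $Q_{ij}(u,0)\ne0$ for $i\ne j$ and $u\ne0$. Hence $\dim V(\mathfrak b)<n-k$, and $\mathfrak b\cap Z$ has height greater than $k$. By~\eqref{eqn:key}, this ideal kills the left side of~\eqref{eqn:pair}. So~\eqref{eqn:pair} follows from~\eqref{eqn:pure}.

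Now let $a=b$, so that $J=J'$ and $w$ is an involution of $Z_J$ preserving $(\ff^J)$. Consider the ideal
\[
\mathfrak c=\{g+w(g)\mid g\in\mu Z_J\}+\bigl((\ff^J)\cap Z_J^w\bigr)
\]
of the ring of invariants $Z_J^w$. By~\eqref{eqn:key} and~\eqref{eqn:kill}, we have $\omega_J(g*\zeta)=0$ for all $g\in\mathfrak c$. The zero set of $\mathfrak c$ in $\Spec Z_J$ is contained in $V(\ff^J)$. It contains none of the points chosen above: such a point is not fixed by $w$, so some $g\in\mu Z_J\otimes\bar\kk$ is nonzero there and zero at its image under $w$. Hence $\mathfrak c\cap Z$ has height greater than $k$. It kills $\omega_J(\zeta)$, so~\eqref{eqn:self} also follows from~\eqref{eqn:pure}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chern}]
By Proposition~\ref{prop:cocycle}, $\omega$ is a chain map $Y\to(R\otimes_Z\cH)[k]$. Define $c_k$ to be the composition
\[
R\xleftarrow{\ \sim\ }Y\xrightarrow{\ \omega\ }(R\otimes_Z\cH)[k]\xrightarrow{R\otimes\iota}R[2k].
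\]
Let $|J|=k$. The inclusion $Y^J\subset Y$ lies over $R_J\subset R$, and the term of $Y^J$ in degree $k$ is $\Omega_J$. So the first morphism in~\eqref{eqn:restrict} equals
\[
R_J\xrightarrow{u_J}\Omega_J[k]\xrightarrow{[\ff^J]\circ\psi_J}(R_J\otimes_Z\cH)[k]\xrightarrow{R_J\otimes\iota}R_J[2k]\to R[2k].
\]
By~\eqref{eqn:gammaJ} and the definition of $[\ff^J]$, the two middle arrows compose to $\gamma_J[k]$. This proves the first assertion.

The groups $\HH^{2k}(R/Z)$ and $\Ext^{2k}_{R_J\otimes_ZR_J^{\opp}}(R_J,R)$ are graded, and restriction preserves the grading. By Lemma~\ref{lem:cone}, the property just proved persists if, on each $R_\beta$, we discard the homogeneous components of $c_k$ of bidegree $(2k,d)$ with $d\notin D_k(\beta)$.
\end{proof}

\section{Finite Generation}
\label{sect:fg}

We first prove finite generation for quiver Hecke algebras and some of their central quotients. We then pass to $\tT$, and finally to $T$.

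\subsection{Quiver Hecke algebras}
Let $\bar Z$ be a quotient of $Z$, and let a bar denote base change to $\bar Z$. All the bimodules in Theorem~\ref{thm:chern} and Lemma~\ref{lem:cone} are flat over $Z$. Applying $(-)\Lot_Z\bar Z$, we obtain classes for $\bar R$ and $\bar R_J$ with the same properties. We keep the names $c_k$ and $v_J$ for them.

\begin{thm}\label{thm:klr}
Suppose that $\bar P$ has finite global dimension, as it does when $\bar Z=Z$. Then $\Ext^*_{\bar R}(M,N)$ is finitely generated over $H=\bar Z[c_1,\dots,c_{n-1}]$ for all finitely generated $\bar R$-modules $M$ and $N$.
\end{thm}
\begin{proof}
Fix $N$. For an $\bar R_J$-module $M$, let $H$ act on $E=\Ext^*_{\bar R_J}(M,N)$ through its action on $N$. We show by induction on $k=|J|$ that $E$ is finitely generated over $H$ whenever $M$ is finitely generated. For $J=\emptyset$, the hypothesis on $\bar P$ implies that $E$ is already finitely generated over $\bar Z$.

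Let $k>0$. By adjunction, \eqref{eqn:restrict} says that $c_k$ and $v_J\Lot_{\bar R_J}\bar R$ agree as morphisms of $(\bar R_J,\bar R)$-bimodules. So $c_k$ and $v_J$ act in the same way on the restriction of $N$ to $\bar R_J$. By naturality, $c_k$ acts on $E$ by composition with the first arrow of a triangle
\[
M\xrightarrow{v_J}M[2k]\to M'\to.
\]
Hence $E/c_kE$ embeds $H$-linearly in $\Ext^{*+1}_{\bar R_J}(M',N)$.

By Lemma~\ref{lem:cone}, the object $M'$ lies in the triangulated category generated by the modules $\bar R_J\otimes_{\bar R_K}M''$, where $K\subsetneq J$ and $M''$ is finitely generated. For such a module,
\[
\Ext^*_{\bar R_J}(\bar R_J\otimes_{\bar R_K}M'',N)=\Ext^*_{\bar R_K}(M'',N)
\]
is finitely generated over $H$ by induction. As $H$ is noetherian, $E/c_kE$ is finitely generated. Since $E$ lives in nonnegative cohomological degrees and $c_k$ has positive degree, $E$ is finitely generated as well.
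\end{proof}

\subsection{Tensor product algebras}
Let $\bar R$, $\tT$ and $T$ be as in Section~\ref{subsect:tensor}. Then $\bar P$ is a product of polynomial rings, so Theorem~\ref{thm:klr} applies to $\bar R$. The exact functor $U\mapsto eUe$ on bimodules sends $c_k$ to a class in $\HH^{2k}(\tT)$, which we again call $c_k$.

\begin{lem}\label{lem:retract}
For finite-dimensional $\tT$-modules $M$ and $N$, the module $\Ext^*_{\tT}(M,N)$ is finitely generated over $\kk[c_1,\dots,c_{n-1}]$.
\end{lem}
\begin{proof}
In $\bar R$, the double crossing of two red strands is zero. Error terms in the other relations involve two strands with the same label, which must be black, and so involve no red--red crossing. Thus $\bar R$ has a grading by the number of red--red crossings. By the basis theorem, $e\bar Re$ lies in degree zero, whereas $e\bar R(1-e)$ and $(1-e)\bar Re$ lie in positive degrees. So $e\bar R(1-e)\bar Re=0$, and $r\mapsto ere$ is an algebra homomorphism $\bar R\to\tT$.

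Inflation along this homomorphism is an exact section of the exact functor $N\mapsto eN$. Therefore the map $\Ext^*_{\bar R}(M,N)\to\Ext^*_{\tT}(M,N)$ induced by the latter functor is surjective. It commutes with the $c_k$, because the map
\[
eUe\Lot_{\tT}eN\to eU\Lot_{\bar R}N
\]
is natural in the complex of bimodules $U$ and is an isomorphism for $U=\bar R$. Finally, $\bar Z$ acts on $N$ through a finite-dimensional quotient. The lemma now follows from Theorem~\ref{thm:klr}.
\end{proof}

The exact sequence in the next proof is a version of one due to Kang and Kashiwara~\cite{KK}.

\begin{lem}\label{lem:epi}
We have $T\Lot_{\tT}T\cong T$.
\end{lem}
\begin{proof}
Call a projective module \emph{violating} if it is a sum of modules $\tT e(\bj)$ with $\bj$ violating. Such a module is killed by $T\otimes_{\tT}(-)$. So it is enough to show that, for each word $\bi$ that is not violating, there is a resolution
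\begin{equation}\label{eqn:viol}
\cdots\to V_2\to V_1\to\tT e(\bi)\to Te(\bi)\to0
\end{equation}
by violating projectives $V_1,V_2,\dots$. We use induction on the length $n$ of $\bi$, letting $\beta$ and $\ell$ vary. For $n=1$ we have $\tT=T=\kk$.

Write $\bi=\bi'j$, and let $\tT'$ and $T'$ be the algebras belonging to $\bi'$. Put $M=T'e(\bi')$. Let $C$ be the algebra of a single strand $j$, so that $C=\kk[x]$ if $j$ is black and $C=\kk$ if $j$ is red. Let $M\circ C$ be the $\tT$-module induced from $M\otimes C$. By the basis theorem, induction is exact, and $M\circ C$ is the direct sum of the spaces $\tau_b\cdots\tau_{n-1}(M\otimes C)$ for $1\le b\le n$. (If $j$ is red, we keep only the part in which the new strand crosses no red strand.)

Inducing the resolution~\eqref{eqn:viol} of $M$, we get a resolution of $M\circ C$ that begins with $\tT e(\bi)$ and continues with violating projectives. In particular, $Te(\bi)$ is the quotient of $M\circ C$ by the submodule generated by $e_v(M\circ C)$. If $j$ is red, then $e_v(M\circ C)=0$, and we are done.

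Suppose that $j$ is black. Every word occurring in $M$ begins with a red letter. So $e_v$ kills the summands with $b\ge2$, and
\[
e_v(M\circ C)=\tau_1\cdots\tau_{n-1}(M\otimes C).
\]
When a generator of $C\otimes\tT'$ is moved past $\tau_1\cdots\tau_{n-1}$, the error terms lie in $F_{n-2}$. They thus contribute only to summands with $b\ge2$, which are killed by $e_v$. Hence $e_v(M\circ C)\cong C\otimes M$ as a $C\otimes\tT'$-module. By adjunction, we obtain an exact sequence
\[
C\circ M\to M\circ C\to Te(\bi)\to0.
\]
The first map is linear for the right action of $C=\kk[x]$, and its source and target are both free of rank $n\dim M$ over $\kk[x]$. Its cokernel is finite-dimensional, so it is injective. Inducing the resolution of $M$ on the other side shows that $C\circ M$ has a resolution consisting entirely of violating projectives. The mapping cone of the two resolutions has the form~\eqref{eqn:viol}.
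\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:fg}]
By Lemma~\ref{lem:epi}, the functor $T\Lot_{\tT}(-)\Lot_{\tT}T$ sends $c_k$ to a class in $\HH^{2k}(T)$. The same lemma implies that $\Ext^*_T(M,N)\cong\Ext^*_{\tT}(M,N)$ for all $T$-modules $M$ and $N$; see~\cite[\S4]{GL}. The inverse of the restriction map is induced by $T\Lot_{\tT}(-)$, so this isomorphism commutes with the $c_k$. The first assertion now follows from Lemma~\ref{lem:retract}.

The only property of the $c_k$ that we have used is~\eqref{eqn:restrict}, and it is preserved by extension of the ground field. Finite generation descends along such an extension. So for the second assertion we may assume that $\kk$ is algebraically closed. The bimodule $A$ then has a finite filtration with quotients $\Hom_\kk(L,L')$, for simple modules $L$ and $L'$. Since
\begin{equation}\label{eqn:hh-ext}
\HH^*(A,\Hom_\kk(L,L'))=\Ext^*_A(L,L'),
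\end{equation}
the long exact sequences show that $\HH^*(A)$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:rational}]
By Theorem~\ref{thm:chern}, we can write $c_k=\sum_{d\in D_k}c_{k,d}$, with $c_{k,d}$ of bidegree $(2k,d)$. Then $\Ext^*_A(M,N)$ is a finitely generated bigraded module over the polynomial ring on the $c_{k,d}$. The first assertion is the Hilbert--Serre theorem.

Under the positivity hypothesis, $j-i$ is bounded below on the set of pairs $(i,j)$ with $\ext^i_A(M,N\langle j\rangle)\ne0$; see~\cite[\S2]{AS}. So a class $c_{k,d}$ with $d<2k$ acts nilpotently on each generator, and hence on the whole module. The module is therefore finitely generated over the remaining $c_{k,d}$.
\end{proof}

\section{Examples and Applications}
\label{sect:example}

\subsection{Link homology}
Let $\mathfrak g$ be a finite-dimensional simple Lie algebra. We use the following features of Webster's construction~\cite[\S\S6--8]{We}. A diagram of the labelled link $\cL$ is cut into crossings, twists, cups and caps. Each piece gives a functor between derived categories of bounded-above complexes over tensor product algebras. Up to shifts, each such functor is either a derived tensor product with a finite-dimensional graded bimodule, or $\RHom$ out of such a bimodule. The composition of these functors begins and ends with graded vector spaces. The homology of $\cL$ is the homology of its value on $\kk$.

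\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:links}]
Suppose that a functor $\RHom_T(U,-)$ of the above kind occurs. It sends simple modules to bounded-above complexes, so $U$ has finite projective dimension over $T$. The functor is then the derived tensor product with $\RHom_T(U,T)$. Thus the complex of $\cL$ has the form
\[
U_r\Lot_{T_r}U_{r-1}\Lot_{T_{r-1}}\cdots\Lot_{T_1}U_0,
\]
where the $T_j$ are tensor product algebras and each $U_j$ is a complex of graded bimodules with finite-dimensional total cohomology.

Put $\mathbb T=T_1\otimes\dots\otimes T_r$ and $U=U_0\otimes_\kk\dots\otimes_\kk U_r$. Then $U$ is a complex of $\mathbb T$-bimodules, and the homology of $\cL$ is the Hochschild homology $\HH_*(\mathbb T,U)$. Its graded dual is $\HH^*(\mathbb T,U^*)$. Let $H$ be the polynomial ring on the classes $c_{k,d}$ of all the $T_j$.

As before, we may assume that $\kk$ is algebraically closed. Then $U^*$ is built by finitely many cones from shifts of the bimodules $\bigotimes_j\Hom_\kk(L_j,L_j')$, with $L_j$ and $L_j'$ simple. By~\eqref{eqn:hh-ext} and the K\"unneth formula, the Hochschild cohomology of such a bimodule is $\bigotimes_j\Ext^*_{T_j}(L_j,L_j')$. This is finitely generated over $H$ by Theorem~\ref{thm:main}\eqref{it:fg}. Hence $\HH^*(\mathbb T,U^*)$ is finitely generated over $H$, and its Poincar\'e series is rational.
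\end{proof}

The ring $H$ in this proof depends on the diagram. We do not claim that the resulting denominator is the smallest possible.

\subsection{The denominators}
Let $\ell=1$, and let $\rho$ satisfy $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$ for all $i\in I$. The set $D_k$ then consists of the numbers
\[
2(\rho,\beta)+2(\lambda,\nu_0)-\sum_{j\ge0}(\nu_j,\nu_j),
\qquad\beta=\nu_0+\nu_1+\dots+\nu_{\hgt\beta-k},
\]
where only $\nu_0$ is allowed to be zero. For $k=\hgt\beta$, the single element is $2(\lambda+\rho,\beta)-(\beta,\beta)$. This is the difference of the Casimir eigenvalues at $\lambda$ and $\lambda-\beta$, familiar from the Shapovalov determinant.

For example, take $\mathfrak{sl}_2$ with highest weight $m$, and let $\beta=r\alpha$ with $2r\le m$. Then $A$ is graded Morita equivalent to the cohomology ring of the Grassmannian of $r$-planes in $\mathbb C^m$; compare~\cite{CR}. For the simple module $L$, Tate's resolution~\cite{Ta} gives
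\[
\Phi_{L,L}(t,q)=\prod_{k=1}^r\frac{1+tq^{2k}}{1-t^2q^{2(m-k+1)}}.
\]
At $t=-1$ this is the inverse of a quantum binomial coefficient, as in~\cite[\S5]{AS}. The $k$th denominator divides $1-t^{2k}q^{2k(m-k+1)}$, which is the factor in Theorem~\ref{thm:main}\eqref{it:rational} given by $\nu_0=k\alpha$ and $\nu_j=\alpha$ for $j>0$. At $q=1$ the series has a pole of order $r=n-1$ at $t=1$. So the number of classes in Theorem~\ref{thm:main}\eqref{it:fg} cannot be lowered in general.

\subsection{Growth of resolutions}
Theorem~\ref{thm:main}\eqref{it:fg} makes the theory of support varieties of~\cite{EHSST} available for all the algebras $T^{\ula}_\beta$. We record two consequences that follow directly.

\begin{prop}
Let $M$ be a finite-dimensional module over $A=T^{\ula}_\beta$, and put $n=\hgt\beta+\ell$.
\begin{enumerate}
\item For large $i$, the multiplicity of each indecomposable projective in the $i$th term of the minimal resolution of $M$ is a quasi-polynomial in $i$ of degree at most $n-2$. In particular, every module over a cyclotomic quiver Hecke algebra has complexity at most $\hgt\beta$.
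\item If $\Ext^i_A(M,M)=0$ for all large $i$, then $M$ has finite projective dimension.
\end{enumerate}
\end{prop}
\begin{proof}
For a simple module $L$, the series $\sum_it^i\dim\Ext^i_A(M,L)$ becomes a polynomial after multiplication by $\prod_{k=1}^{n-1}(1-t^{2k})$. This gives the first assertion. Under the hypothesis of the second, every $c_k$ acts nilpotently on $M$, and hence on $\Ext^*_A(M,A/\rad A)$. Being finitely generated over $\kk[c_1,\dots,c_{n-1}]$, this module is then finite-dimensional.
\end{proof}

\end{document}
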